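\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Conj}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand\calO{\mathcal O}
\newcommand\calG{\mathcal G}
\newcommand\calJ{\mathcal J}
\newcommand\calP{\mathcal P}
\newcommand\calC{\mathcal C}
\newcommand\FF{\mathbb F}
\newcommand\bbA{\mathbb A}
\newcommand\grg{\mathfrak g}
\newcommand\grm{\mathfrak m}
\newcommand\grj{\mathfrak j}
\newcommand\grs{\mathfrak s}
\newcommand\gl{\mathfrak{gl}}
\newcommand\ssl{\mathfrak{sl}}
\newcommand\tZ{\widetilde Z}
\newcommand\eps{\varepsilon}
\newcommand\ord{\operatorname{ord}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Ad{\operatorname{Ad}}

\begin{document}

\title[Rational singularities and push-forwards of measures]
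{Rational singularities and push-forwards of measures over local fields
of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a local field of characteristic $p>0$ and let $\phi:X\to Y$ be a flat
morphism of smooth $K$-varieties whose geometric fibers have rational
singularities. We show that $\phi$ takes every smooth compactly supported measure
on $X(K)$ to a measure with bounded, and in fact H\"older continuous, density.
This was conjectured by Aizenbud, Gourevitch, Kazhdan and Sayag; in characteristic
zero it is a theorem of Aizenbud and Avni. There is no restriction on $p$, and no
conjecture on resolution of singularities is used. The same conclusion holds for
$F$-rational fibers. As an application, we bound the degree of representation
growth of $G(\FF_q[[t]])$ by an absolute constant, for all simply connected simple
Chevalley groups $G$ with perfect Lie algebra.
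\end{abstract}
\maketitle

\section{Introduction}

\subsection{}\label{notation}
Let $K=\FF_q((t))$ be a local field of characteristic $p$, with ring of integers
$\calO$ and absolute value normalized by $|t|=q^{-1}$. Let $k$ be an algebraic
closure of $K$. We write $\vol$ or $dx$ for the Haar measure on $K^n$ which gives
mass $1$ to $\calO^n$. For a polynomial, or a finite collection of polynomials, $P$
over $K$ we denote by $\|P\|$ the largest absolute value of a coefficient. If $P$
has coefficients in $k((s))$, then $\ord P$ denotes the smallest $s$-adic valuation
of a coefficient.

Let $X$ be a smooth variety over $K$. A measure on $X(K)$ is \emph{smooth} if it
has locally constant density in analytic charts. It has \emph{H\"older density} if
in such charts it has a density which is locally H\"older continuous. We denote by
$\Omega_X$ the sheaf of forms of top degree.

\subsection{Integration on singular varieties}\label{BKidea}
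Let $Z$ be a variety over $k$ and let $i:Z^{sm}\to Z$ be the embedding of its smooth
locus. Following \cite{AGKS1}, we say that $Z$ has \emph{rational singularities} if
it is normal and Cohen--Macaulay, and there is a proper birational map
$\eta:\tZ\to Z$ with $\tZ$ smooth such that
$\eta_*\Omega_{\tZ}=i_*\Omega_{Z^{sm}}$.

Braverman and Kazhdan used this property of affine Schubert varieties to construct
Hecke operators for two-dimensional local fields \cite[\S 2]{BK}. Their argument is
that a top form $\omega$ on $Z^{sm}$ becomes regular on $\tZ$, so that the measure
$|\omega|$ has finite mass near the singular points. It needs only one resolution
and works in every characteristic. The subject of this paper is the behavior of such
integrals when $Z$ moves in a family.

\subsection{Families}
Let $\phi:X\to Y$ be a flat morphism of smooth varieties whose geometric fibers have
rational singularities. Over a non-archimedean local field of characteristic zero,
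Aizenbud and Avni \cite[Theorem 3.4]{AA1} proved that $\phi$ takes smooth compactly
supported measures to measures with continuous density (see \cite{Re} for the
archimedean case). Their proof makes repeated use of Hironaka's theorem. It also uses
Grauert--Riemenschneider vanishing, which fails in characteristic $p$. The following
conjecture is due to Aizenbud, Gourevitch, Kazhdan and Sayag
\cite[\S 1.3.1]{AGKS1}; in their terminology it says that a geometrically FRS map is
analytically FRS.

\begin{Conj}\label{conj}
Let $\phi:X\to Y$ be a flat morphism of smooth $K$-varieties such that
$\phi^{-1}(y)$ has rational singularities for all $y\in Y(k)$. Then $\phi_*\mu$ has
bounded density for every smooth compactly supported measure $\mu$ on $X(K)$.
\end{Conj}

For a morphism defined over $\mathbb Z$, bounds of this kind are known when $p$ is
large in terms of $\phi$ (cf.\ \cite{CGH}). For fixed $p$ and a general map, Glazer
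and Hendel showed that the density lies in $L^{1+\eps}$ for some $\eps>0$
(\cite{GH} and the appendix to \cite{AGKS2}). The stronger published results
concern the characteristic polynomial map. On $\gl_n$ its push-forwards are bounded
if $p>n/2$ \cite{AGKS1}, and they lie in all $L^a$, $a<\infty$, for any $p$
\cite{AAGKS1}. The latter result is extended to unitary groups in odd characteristic
in \cite{AAGKS2}.

\subsection{The main result}
We prove a stronger statement, in which only one fiber is assumed to be good.

\begin{Thm}\label{main}
Let $\phi:X\to Y$ be a flat morphism of smooth $K$-varieties and let $x\in X(K)$.
Assume that the geometric fiber through $x$ has rational singularities in a Zariski
neighborhood of $x$. Then there is an open neighborhood $U\subset X(K)$ of $x$ such
that $\phi_*\mu$ has H\"older density for every smooth measure $\mu$ with compact
support in $U$. In particular, Conjecture \ref{conj} is true.
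\end{Thm}

Here is an outline of the proof. Suppose that $\phi$ is a polynomial map
$\bbA^n\to\bbA^d$. The density of $\phi_*\mu$ at $y$ is an integral over
$\phi^{-1}(y)$. The argument of Section \ref{BKidea} shows that it converges for a
good fiber. It says nothing about nearby fibers, since the resolution need not deform.
To obtain a uniform bound we shall

\smallskip
a) replace volumes by algebraic objects of bounded complexity;

b) estimate these objects by applying the argument of Section \ref{BKidea} over the
field $k((s))$, which contains the two-dimensional local field $K((s))$, with
dimensions of jet spaces in place of volumes.

\smallskip\noindent
The objects in a) are polynomial maps $\Phi:\bbA^n\to\bbA^n$, which we call
\emph{polydiscs}. We write $u=(u_1,\dots,u_n)$ for the coordinates on the source and
set
$$
\Delta(\Phi)=\det\Phi'(0).
$$
The main new point is that a set defined by polynomial inequalities contains a
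polydisc of bounded degree which accounts for its volume, up to a small power.

\begin{Prop}\label{polydisc}
Given $n,D\geq1$ and $\eps>0$, there exist $N$ and $H_0$ with the following property.
Let $H\geq H_0$ and let $P=(P_j)$ be a collection of at most $D$ polynomials in
$K[x_1,\dots,x_n]$ of degree at most $D$, with $\|P\|\leq H$. Assume that the set
$$
S=\{x\in\calO^n:\ |P_j(x)|\leq 1\text{ for all }j\}
$$
has volume at least $H^{-1}$. Then there is $\Phi\in\calO[u]^n$ of degree at most $N$
such that
$$
\|P\circ\Phi\|\leq 1\qquad\text{and}\qquad |\Delta(\Phi)|\geq H^{-\eps}\vol(S).
$$
\end{Prop}

Since $N$ does not depend on $H$, a sequence of polydiscs which are too large gives a
single polydisc over $k((s))$ which is too large. Step b) excludes this.

\medskip\noindent
{\bf Remarks.}
1. Conjecture \ref{conj} has a converse for normal fibers which admit a resolution;
see Section \ref{converse}.

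\noindent
2. We do not prove the theorem for fibers which are only assumed to be canonical in
the sense of divisorial valuations. There is, however, a version whose hypothesis
involves no resolution, and we state it next.

\subsection{A variant}\label{variant}
Let $\phi:X\to Y$ be a morphism of smooth $K$-varieties and let $x\in X(K)$. Let
$\phi_1,\dots,\phi_d$ be the pull-backs of local parameters at $\phi(x)$, and let
$\calJ\subset\calO_{X,x}$ be the ideal of $d\times d$ minors of the differential of
$\phi$. For a power $Q$ of $p$, let $\grm^{[Q]}$ be the ideal generated by the $Q$-th
powers of the elements of the maximal ideal $\grm$. Consider the condition
\begin{equation}\tag{F}
\calJ\cdot(\phi_1\cdots\phi_d)^{Q-1}\not\subset\grm^{[Q]}
\quad\text{for some power $Q>1$ of $p$.}
\end{equation}
It can be checked over $k$ and in formal coordinates. It holds if $\phi$ is flat and
the geometric fiber is $F$-rational at $x$. Indeed, an $F$-finite Gorenstein
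$F$-rational local ring is a strongly $F$-regular domain \cite{HH}. Hence $\calJ$
does not vanish on the fiber, and (F) is the criterion of Fedder and Glassbrenner
\cite{Fe,Gl} for complete intersections.

\begin{Thm}\label{main'}
The conclusion of Theorem \ref{main} holds whenever $\phi$ satisfies {\rm(F)} at $x$.
In particular, it holds if $\phi$ is flat and the geometric fiber is $F$-rational at
$x$.
\end{Thm}

\subsection{Counting points and representations}
We give two applications. Their counterparts in characteristic zero, and in
characteristic large in terms of the variety or the group, are due to Aizenbud and
Avni \cite{AA1,AA2}.

\begin{Cor}\label{points}
Let $Z$ be a local complete intersection of finite type and pure dimension $r$ over
$\FF_q$. Assume that $Z_k$ has rational singularities or is $F$-rational. Then there
are $c\geq0$ and $\delta>0$ such that
$$
\#Z(\FF_q[t]/t^m)=\bigl(c+O(q^{-\delta m})\bigr)q^{rm}\qquad(m\to\infty).
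$$
\end{Cor}

For a profinite group $\Gamma$ put $\zeta_\Gamma(a)=\sum_\pi(\dim\pi)^{-a}$, where
$\pi$ runs over the irreducible continuous complex representations of $\Gamma$.

\begin{Thm}\label{growth}
Let $G$ be a simply connected simple Chevalley group over $K$ whose Lie algebra is
perfect. Then $\zeta_\Gamma(990)<\infty$ for every compact open subgroup
$\Gamma\subset G(K)$. If $G=SL_n$ with $n\geq3$, then $\zeta_\Gamma(34)<\infty$.
\end{Thm}

The assumption excludes only $Sp_{2l}$, $l\geq1$, in characteristic $2$. The
constants have not been optimized; what matters is that they depend neither on $p$
nor on the rank.

\subsection{Attributions}
The starting point of Section \ref{arcs} is the argument of \cite{BK} recalled above.
The dimension count in Lemma \ref{jets} is one half of the change of variables
formula of Denef and Loeser \cite{DL}. Section \ref{ambient} follows Musta\c t\u a's
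proof of semicontinuity \cite{Mu} and the proof of inversion of adjunction in
\cite{EMY,EM}, which was carried over to characteristic $p$ in \cite{IR}. Section
\ref{cartier} adapts an argument of Hara and Watanabe \cite{HW}. In the proof of
Proposition \ref{polydisc} we choose coordinates by maximizing a Jacobian, as in
\cite{NSW}; the maximized quantity is a finite version of Temkin's K\"ahler seminorm
\cite{Te}. The strategy of Section \ref{comm} is that of \cite{AA1}, and the quadratic
weights used there are modeled on \cite{St}.

\section{Some estimates for arcs on singular fibers}\label{arcs}

In this section we carry out step b). Throughout, $\phi=(\phi_1,\dots,\phi_d)$ is a
polynomial map $\bbA^n\to\bbA^d$ over $k$ with $d\geq1$ and $\phi(0)=0$. We set
$Z=\phi^{-1}(0)$ and $r=n-d$, and we denote by $J$ the collection of $d\times d$
minors of the Jacobian matrix $\phi'$.

\subsection{The basic inequality}
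We assume that $\phi$ satisfies either (F) at $0$, or the condition
\begin{equation}\tag{R}
\text{near $0$, the scheme $Z$ has dimension $r$ and rational singularities.}
\end{equation}
In both cases $J\neq0$. For a polydisc $\Phi$ put
$\phi_\Phi=\phi\circ\Phi-\phi(\Phi(0))$.

\begin{Thm}\label{ineq}
There is an integer $b\geq1$ such that every $\Phi\in k[[s]][u]^n$ with
$\Phi\equiv0\bmod s$ satisfies
$$
\ord\Delta(\Phi)\ \geq\ d\,\ord\phi_\Phi+\frac1b\ord(J\circ\Phi).
$$
\end{Thm}

We may assume that $\Delta(\Phi)\ne0$. Then $\Phi$ is dominant, so the numbers
$$
\nu=\ord\Delta(\Phi),\qquad m=\ord\phi_\Phi,\qquad e=\ord(J\circ\Phi)
$$
are finite. Put $y=\phi(\Phi(0))\in(sk[[s]])^d$. We use this notation in Sections
\ref{ambient} and \ref{cartier}.

\subsection{Jets and the resolution}
Let $R_M=k[s]/s^M$. For a scheme $V$ of finite type over $k$ we regard $V(R_M)$ as
the set of $k$-points of the jet scheme. In particular, its constructible subsets
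have a dimension.

\begin{Lem}\label{smooth}
Let $V$ be a smooth irreducible variety of dimension $r$ and let $\grj$ be a non-zero
sheaf of ideals on $V$. Let $b\geq1$ be an upper bound for the orders of vanishing of
$\grj$ at closed points. Then for $M>e\geq0$
$$
\dim\{\gamma\in V(R_M):\ \gamma^*\grj\subset(s^e)\}\leq rM-e/b.
$$
\end{Lem}

\begin{proof}
We may assume that $e\geq1$. Then $\gamma(0)$ lies in the zero set of $\grj$, which
has dimension at most $r-1$. Fix $\gamma(0)$. In suitable formal coordinates
$z_1,\dots,z_r$ at this point, $\grj$ contains a Weierstrass polynomial in $z_r$ of
degree at most $b$. Fix also the first $r-1$ coordinates of $\gamma$ and lift them to
$sk[[s]]$. A lift of the last coordinate must differ from a root of the resulting
monic polynomial by an element of valuation at least $e/b$. This leaves finitely many
possibilities for it modulo $s^{\lceil e/b\rceil}$. So the dimension is at most
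$(r-1)+(r-1)(M-1)+M-e/b$.
\end{proof}

\begin{Lem}\label{jets}
Assume {\rm(R)}. There is $b\geq1$ such that for all $e\geq0$ and $M>3e$ the set
$$
Z_{M,e}=\{\gamma\in(sR_M)^n:\ \phi(\gamma)=0,\ \ord J(\gamma)=e\}
$$
has dimension at most $rM-e/b$.
\end{Lem}

\begin{proof}
Replace $Z$ by an irreducible neighborhood of $0$ which has a resolution
$\eta:\tZ\to Z$ as in Section \ref{BKidea}. Let $\grj\neq0$ be the ideal on $\tZ$
generated by $J$, and choose $b$ for it as in Lemma \ref{smooth}. Let $\omega$ be the
form $dx_1\cdots dx_n/d\phi_1\cdots d\phi_d$ on $Z^{sm}$. The restriction to $Z^{sm}$
of any $dx_{i_1}\wedge\dots\wedge dx_{i_r}$ equals $\omega$ times the complementary
minor of $\phi'$, up to sign. Since $\eta^*\omega$ is regular on $\tZ$, we see that
\begin{equation}\label{minors}
\text{the $r\times r$ minors of the differential of $\tZ\to\bbA^n$ lie in $\grj$.}
\end{equation}

Put $L=M-e$, so that $L>2e$. Let $Z'$ be the image of $Z_{M,e}$ in $R_L^n$. The fiber
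of $Z_{M,e}\to Z'$ through $\gamma$ consists of the jets $\gamma+s^Lv$, where $v$ lies
in the kernel of $\phi'(\gamma):R_e^n\to R_e^d$. The exponents of the elementary
divisors of $\phi'(\gamma)$ add up to $e$. So the cokernel has dimension $e$, and
\begin{equation}\label{first}
\dim Z_{M,e}\leq\dim Z'+re+e.
\end{equation}

By Newton's lemma, every point of $Z'$ is the reduction of a $k[[s]]$-point of $Z$
whose generic point lies in $Z^{sm}$. By the implicit function theorem, any $s$-adic
neighborhood of this point in $Z(k((s)))$ is Zariski dense. So we may assume that its
generic point lies in the open set over which $\eta$ is an isomorphism. It then lifts
to $\tZ$ by properness. Therefore $Z'$ is contained in the image of
$$
\tZ'=\{\gamma\in\tZ(R_L):\ \gamma^*\grj\subset(s^e)\}\longrightarrow R_L^n.
$$

We claim that all non-empty fibers of this map have dimension at least $e$. Let
$\gamma\in\tZ'$. Since $L>2e$, the jets congruent to $\gamma$ modulo $s^{L-e}$ lie in
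$\tZ'$ and form a torsor under $R_e^r$. On this torsor the map is affine, and its
linear part is the differential $R_e^r\to R_e^n$ of $\tZ\to\bbA^n$ along $\gamma$. Let
$s^{a_1},\dots,s^{a_r}$, with $0\leq a_i\leq e$, be its elementary divisors. By
\eqref{minors} we have $\sum a_i\geq e$, and $\sum a_i$ is the dimension of the
kernel. This proves the claim.

Lemma \ref{smooth} now gives $\dim Z'\leq rL-e/b-e$. It remains to apply
\eqref{first}.
\end{proof}

\subsection{Proof of Theorem \ref{ineq} under the assumption (R)}\label{ambient}
Take $b$ from Lemma \ref{jets} and fix $M>\max(\nu,m,e)$. Consider the closed set
$$
W_y=\{\gamma\in(sR_M)^n:\ \phi(\gamma)\equiv y\bmod s^m,\ \
J(\gamma)\equiv0\bmod s^e\}.
$$
The polydisc $\Phi$ defines a morphism of affine spaces $R_M^n\to R_M^n$ with image in
$W_y$. Its differential at $0$ is multiplication by $\Phi'(0)$, which has rank
$nM-\nu$ over $k$. The generic rank is at least as large, so $\dim W_y\geq nM-\nu$.

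Next we remove $y$. Let $C$ be an irreducible component of $W_y$. The closure of
$$
\{(\lambda,\gamma(\lambda s)):\ \lambda\in k^*,\ \gamma\in C\}
\subset\bbA^1\times(sR_M)^n
$$
is irreducible of dimension $\dim C+1$ and contains $(0,0)$. Its fiber over
$\lambda=0$ therefore has dimension $\dim C$. This fiber lies in $W_0$, because
$y\equiv0\bmod s$. Hence $W_0$ has a component $C_0$ of dimension at least $nM-\nu$.
Being closed and stable under $s\mapsto\lambda s$, it contains $0$.

Choose an arc $\gamma_0\in(sk[[s]])^n$ on $Z$ whose generic point lies in $Z^{sm}$.
After substituting $s^M$ for $s$, we have $\gamma_0\equiv0\bmod s^M$. Let
$e_0=\ord J(\gamma_0)<\infty$ and take $M'>\max(M,3e_0)$. The preimage of $C_0$ in
$(sR_{M'})^n$ is irreducible of dimension at least $nM'-\nu$, and it contains
$\gamma_0$. On this preimage the condition $\phi(\gamma)=0$ amounts to $d(M'-m)$
equations, and $\gamma_0$ satisfies them. So a component $C_1$ of their zero set which
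passes through $\gamma_0$ has
$$
\dim C_1\geq nM'-\nu-d(M'-m)=rM'-\nu+dm.
$$
The generic value $e'$ of $\ord J$ on $C_1$ satisfies $e\leq e'\leq e_0$. Thus a dense
open subset of $C_1$ lies in $Z_{M',e'}$, and Lemma \ref{jets} gives
$\dim C_1\leq rM'-e/b$. We conclude that $\nu\geq dm+e/b$. \qed

\subsection{Proof of Theorem \ref{ineq} under the assumption (F)}\label{cartier}
Let $Q=p^a$ be as in (F). There is a product $j$ of a minor and a monomial such that
$(x_1\cdots x_n)^{Q-1}$ occurs in $j(\phi_1\cdots\phi_d)^{Q-1}$. Then this monomial
occurs in
$$
h=j\prod_i(\phi_i-y_i)^{Q-1}\in k[[s]][x]
$$
with a unit coefficient.

We work over the perfect closure of $k((s))$. Let $\calC$ be the $a$-th iterate of
the Cartier operator on top forms. With $dx/x=\bigwedge dx_i/x_i$, it sends
$c\,x^\alpha dx/x$ to $c^{1/Q}x^{\alpha/Q}dx/x$ if $Q$ divides $\alpha$, and to $0$
otherwise. It commutes with pull-backs under morphisms of smooth varieties
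(cf.\ \cite[\S7]{Ka}). We have $\calC(h\,dx)=w\,dx$, where $w$ has integral
coefficients and its constant term is a unit. Since $\Phi\equiv0\bmod s$, it follows
that $\ord(w\circ\Phi)=0$. Put $\Theta=\det\Phi'(u)$. Then
$$
\calC\bigl((h\circ\Phi)\,\Theta\,du\bigr)=(w\circ\Phi)\,\Theta\,du,
$$
and therefore $Q\ord\Theta\geq\ord(h\circ\Phi)+\ord\Theta$. Since $\nu\geq\ord\Theta$
and $\ord(h\circ\Phi)\geq e+(Q-1)dm$, the theorem holds with $b=Q-1$. \qed

\subsection{Application to polydiscs over $K$}
Assume now that $\phi$ has coefficients in $K$. Let $\calP_N$ be the affine space of
polydiscs of degree at most $N$. It is important that the exponent $b$ below does not
depend on $N$.

\begin{Cor}\label{overK}
Let $b$ be as in Theorem \ref{ineq}. For every $N$ there is a constant $C$ such that
all $\Phi$ in some neighborhood of $0$ in $\calP_N(K)$ satisfy
\begin{equation}\label{Kineq}
|\Delta(\Phi)|\leq C\,\|\phi_\Phi\|^d\,\|J\circ\Phi\|^{1/b}.
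\end{equation}
\end{Cor}

\begin{proof}
Let $h_1,\dots,h_l$ be all the products of $db$ coefficients of $\phi_\Phi$ (with
repetitions allowed) and one coefficient of $J\circ\Phi$. These are polynomial
functions on $\calP_N$. If the assertion is false, there is a sequence in
$\calP_N(K)$ tending to $0$ along which $\Delta\neq0$ and all $h_i/\Delta^b$ tend to
$0$. Then the origin of $\calP_N\times\bbA^l$ lies in the Zariski closure of the graph
of the map $(h_i/\Delta^b):\{\Delta\ne0\}\to\bbA^l$.

Choose an irreducible curve over $k$ in this closure which passes through the origin
and meets the graph. Normalize it and complete at a point over the origin. We get
$\Phi\in\calP_N(k[[s]])$ with $\Phi\equiv0\bmod s$, $\Delta(\Phi)\neq0$ and
$\ord h_i(\Phi)>b\ord\Delta(\Phi)$ for all $i$. This contradicts Theorem \ref{ineq}.
\end{proof}

\section{The push-forward measures}

We now prove Theorems \ref{main} and \ref{main'}. We first show how Proposition
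\ref{polydisc} settles the case of polynomial maps, and then prove the proposition.

\subsection{Polynomial maps}
Let $\phi$ and $b$ be as in Corollary \ref{overK}.

\begin{Prop}\label{affine}
There is a compact open neighborhood $U$ of $0$ in $K^n$ such that for every locally
constant function $f$ on $U$ the measure $\phi_*(f\,dx)$ has a density which is
H\"older continuous with exponent $1/(4b)$.
\end{Prop}

\begin{proof}
Let $D$ bound the number and the degrees of the polynomials in the collection
$(\phi,J)$. Put $\eps=1/(6b(d+1))$ and take $N,H_0$ from Proposition \ref{polydisc}.
Replacing $\phi(x)$ by $\phi(t^cx)$ with $c$ large, and changing $C$, we may assume
that $\phi$ has coefficients in $\calO$ and that \eqref{Kineq} holds on all of
$\calP_N(\calO)$. We take $U=\calO^n$.

For $e\geq0$ and $y\in\calO^d$ put $m=2e+1$ and
$$
S_{e,y}=\{x\in\calO^n:\ \phi(x)\equiv y\bmod t^m,\ \ J(x)\equiv0\bmod t^e\}.
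$$
We claim that
\begin{equation}\label{volume}
\vol(S_{e,y})\leq C'q^{-dm-e/(2b)},
\end{equation}
with $C'$ independent of $e$ and $y$. Put $H=q^{3(d+1)e}$. We may assume that $e\geq1$
and $H\geq H_0$. If $\vol(S_{e,y})<H^{-1}$, then \eqref{volume} is clear. Otherwise
apply Proposition \ref{polydisc} to $P=(t^{-m}(\phi-y),\,t^{-e}J)$. It gives
$\Phi\in\calP_N(\calO)$ with $\|\phi_\Phi\|\leq q^{-m}$ and
$\|J\circ\Phi\|\leq q^{-e}$. By \eqref{Kineq},
$$
\vol(S_{e,y})\leq H^\eps|\Delta(\Phi)|\leq q^{e/(2b)}\cdot Cq^{-dm-e/b}.
$$
This proves \eqref{volume}.

Let $U_e\subset\calO^n$ be the set where the smallest valuation of a minor is $e$.
These sets cover $\calO^n$ up to a set of measure zero. Choose $a\geq1$ such that $f$
is constant on the cosets of $t^a\calO^n$. We claim that $\phi_*(f1_{U_e}dx)$ is
invariant under translations by $t^{2e+a}\calO^d$.

Indeed, $U_e$ is a union of cosets of $t^{e+a}\calO^n$. On such a coset $f$ is
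constant and one of the minors, say the one in the first $d$ variables, has valuation
$e$ everywhere. Fix the other variables. On the resulting slice $x+t^{e+a}\calO^d$ let
$B$ be the $d\times d$ Jacobian matrix at $x$. Since $t^eB^{-1}$ is integral, Taylor's
formula gives
$$
\phi(x+t^{e+a}v)=\phi(x)+t^{e+a}B\,(v+t\psi(v)),\qquad \psi\in\calO[v]^d.
$$
The map $v\mapsto v+t\psi(v)$ is a measure preserving bijection of $\calO^d$. So Haar
measure on the slice is pushed to Haar measure on a coset of $t^{e+a}B\calO^d$. This
lattice contains $t^{2e+a}\calO^d$, and the claim follows.

Thus $\phi_*(f1_{U_e}dx)$ has a density $\rho_e$ which is constant on the cosets of
$t^{2e+a}\calO^d$. For $f=1$ we can take $a=1$, and then
$\rho_e(y)\leq q^{dm}\vol(S_{e,y})$. Hence for any $f$ we have
$$
|\rho_e|\leq C'q^{-e/(2b)}\sup|f|.
$$
So $\rho=\sum_e\rho_e$ converges uniformly, and it is the density of $\phi_*(f\,dx)$.
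If $y\equiv y'\bmod t^{2e+a}$, the terms of index at most $e$ agree at $y$ and $y'$.
Therefore $\rho(y)-\rho(y')=O(q^{-e/(2b)})$.
\end{proof}

\subsection{Frames}\label{frames}
We turn to Proposition \ref{polydisc}. Let $E=K(x_1,\dots,x_n)$. We say that
$h\in E$ has degree at most $D$ if it is a quotient of two polynomials of degree at
most $D$. For $g=(g_1,\dots,g_n)\in(E^*)^n$ put
$$
\ell(g)=\det\Bigl(\frac1{g_i}\frac{\partial g_i}{\partial x_j}\Bigr)\in E,
$$
and call $g$ a \emph{frame} if $\ell(g)\neq0$. A frame determines $K$-linear
derivations $\delta_i=g_i\,\partial/\partial g_i$ of $E$. By Cramer's rule,
\begin{equation}\label{cramer}
\delta_ih=h\cdot\frac{\ell(g_1,\dots,g_{i-1},h,g_{i+1},\dots,g_n)}{\ell(g)}
\qquad(h\in E^*).
\end{equation}

In characteristic $p$ these derivations do not see Taylor coefficients of order $p$
and higher. We shall control those by extracting $p$-th roots. The elements
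$t,x_1,\dots,x_n$ form a $p$-basis of $E$. The differentials $dt,dg_1,\dots,dg_n$ form
a basis of $\Omega^1_{E/E^p}$, so $t,g_1,\dots,g_n$ is a $p$-basis too. Hence every
$h\in E$ has a unique expansion
\begin{equation}\label{expand}
h=\sum_{c,\alpha}t^cg^\alpha h_{c,\alpha}^p,\qquad 0\leq c<p,\quad
\alpha\in\{0,\dots,p-1\}^n,\quad h_{c,\alpha}\in E.
\end{equation}
The derivation $\delta_i$ multiplies the term of index $(c,\alpha)$ by $\alpha_i$.
Therefore
\begin{equation}\label{project}
g^\alpha\sum_ct^ch_{c,\alpha}^p=\prod_{i=1}^n\bigl(1-(\delta_i-\alpha_i)^{p-1}\bigr)h.
\end{equation}

\begin{Lem}\label{elementary}
\begin{enumerate}
\item The degrees of $\delta_ih$ and $h_{c,\alpha}$ are bounded in terms of $n$, $p$
and the degrees of $h,g_1,\dots,g_n$.
\item For a non-zero polynomial $A$ of degree at most $D$ and $0<\tau<1$,
$$
\vol\{x\in\calO^n:\ |A(x)|\leq\tau\|A\|\}\leq nD\,\tau^{1/(nD)}.
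$$
\item Let $g$ be a frame of degree at most $D$ and let $\rho_1,\dots,\rho_n>0$. Then
the integral of $|\ell(g)|\,dx$ over the set where $|g_i|=\rho_i$ for all $i$ is at
most $D^n$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For $\delta_ih$ use \eqref{cramer}. Then \eqref{project} shows that
$\sum_ct^ch_{c,\alpha}^p=A/B$, with $A$ and $B$ polynomials of bounded degree. The
identity $AB^{p-1}=\sum_ct^c(Bh_{c,\alpha})^p$ is the expansion of a polynomial in the
$p$-basis $t,x_1,\dots,x_n$. So the $Bh_{c,\alpha}$ are polynomials of bounded degree.

(2) Let $n=1$. For $x\in\calO$ the ratio $|A(x)|/\|A\|$ is the product of $|x-\xi|$
over the roots $\xi\in k$ with $|\xi|\leq1$. So our set lies in at most $D$ balls of
radius $\tau^{1/D}$. For $n>1$ regard $A$ as a polynomial in $x_n$ and choose a
coefficient $A_1$ with $\|A_1\|=\|A\|$. Use induction on the set where
$|A_1|\leq\tau^{(n-1)/n}\|A\|$. On its complement use the case $n=1$, with
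$\tau^{1/n}$ in place of $\tau$.

(3) Away from a set of measure zero, $g$ is a local analytic isomorphism to $(K^*)^n$.
Its fibers there have at most $D^n$ points by B\'ezout's theorem. The measure
$|\ell(g)|\,dx$ is the pull-back of $dy/|y_1\cdots y_n|$, and the latter gives mass at
most $1$ to the set where $|y_i|=\rho_i$ for all $i$.
\end{proof}

\subsection{The construction of the polydisc}
We now prove Proposition \ref{polydisc}. Choose integers $a\geq1$ and $T$ such that
$$
Q:=p^a\geq 3n/\eps,\qquad T\geq 6n^2Q/\eps,
$$
and put $w=a+np$ and $N=Q-1$. Below, the constants $C_i$ and the meaning of ``$H$ is
large'' depend only on $n,D,\eps$ and $K$.

Define finite subsets $\calG_0\subset\calG_1\subset\cdots$ of $E^*$ as follows. The
set $\calG_0$ consists of the $x_i$ and the non-zero $P_j$. To obtain $\calG_{i+1}$,
we add to $\calG_i$ all non-zero elements $\delta_jh$ and $h_{c,\alpha}$, formed for
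all $h\in\calG_i$ and all frames with entries in $\calG_i$. By Lemma
\ref{elementary}(1), the cardinality of $\calG_{Tw}$ and the degrees of its elements
are at most some constant $C_1$. Fix a numerator and a denominator of degree at most
$C_1$ for each of these elements. Where none of them vanishes, put
$$
\Lambda_i(x)=\max_{g\in\calG_i^n}|\ell(g)(x)|,\qquad 0\leq i\leq Tw.
$$

\smallskip\noindent
\emph{Step 1. Choice of a point and a frame.}
Remove from $S$ the points at which one of the chosen numerators or denominators $A$
satisfies $|A(x)|\leq H^{-2nC_1}\|A\|$. By Lemma \ref{elementary}(2) the removed set
has volume at most $2nC_1^2H^{-2}$. So for large $H$ the remaining set $S'$ has volume
at least $\vol(S)/2$. On $S'$ every element of $\calG_{Tw}$ is regular and non-zero,
and its absolute value takes at most $C_2\log H$ values. By Lemma \ref{elementary}(3),
$$
\int_{S'}\Lambda_{Tw}\,dx\leq C_3(\log H)^n.
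$$
Hence there is $z\in S'$ such that
\begin{equation}\label{Lambda}
\Lambda_{Tw}(z)\leq 2C_3(\log H)^n/\vol(S).
\end{equation}
For large $H$ the right hand side is at most $H^2$. On the other hand,
$\Lambda_0(z)\geq|z_1\cdots z_n|^{-1}\geq1$. So for some
$l\in\{0,w,\dots,(T-1)w\}$ we have
$$
\Lambda_{l+w}(z)\leq\theta\,\Lambda_l(z),\qquad\text{where }\theta=H^{2/T}.
$$
Fix a frame $g\in\calG_l^n$ with $|\ell(g)(z)|=\Lambda_l(z)$. From now on $\delta_j$
and $h_{c,\alpha}$ refer to this frame. By \eqref{cramer},
\begin{equation}\label{derivative}
|\delta_jh(z)|\leq\theta\,|h(z)|\qquad\text{for all }h\in\calG_{l+w}.
\end{equation}

\smallskip\noindent
\emph{Step 2. There is almost no cancellation in \eqref{expand}.}
Let $h\in\calG_i$ with $l\leq i<l+a$. Applying at most $n(p-1)$ derivations $\delta_j$
to $h$, we stay inside $\calG_{l+w}\cup\{0\}$. So by \eqref{derivative} the absolute
value of \eqref{project} at $z$ is at most $\theta^{n(p-1)}|h(z)|$. The functions
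$h_{c,\alpha}$ lie in $\calG_{i+1}\cup\{0\}$, so they are regular at $z$, with values
in $K$. For fixed $\alpha$ the non-zero terms $t^ch_{c,\alpha}(z)^p$ have valuations
which are distinct modulo $p$. Consequently
$$
|t^cg(z)^\alpha h_{c,\alpha}(z)^p|\leq\theta^{n(p-1)}|h(z)|
\qquad\text{for all }c,\alpha.
$$

It follows by induction on $j\leq a$ that every $h\in\calG_0$ is a finite sum of terms
$t^cg^\alpha f^{p^j}$, with non-negative exponents $c,\alpha$ and with
$f\in\calG_{l+j}$, each of which has absolute value at most
$\theta^{n(p^j-1)}|h(z)|$ at $z$. Indeed, to pass from $j$ to $j+1$ we expand $f$ by
\eqref{expand} and raise the expansion to the power $p^j$. This costs a factor
$\theta^{n(p-1)p^j}$. Since $z\in S$, we have $|h(z)|\leq1$ for $h\in\calG_0$. Taking
$j=a$, we obtain for every $h\in\calG_0$ an identity
\begin{equation}\label{Qexpand}
h=\sum t^cg^\alpha f^Q,\qquad |t^cg(z)^\alpha f(z)^Q|\leq\theta^{nQ},
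\end{equation}
in which all $f$ are regular at $z$.

\smallskip\noindent
\emph{Step 3. Inverting the frame.}
Since $\ell(g)(z)\ne0$, there is a unique $\widehat\Psi\in K[[u]]^n$ such that
$$
\widehat\Psi(0)=z,\qquad g_i(\widehat\Psi(u))=g_i(z)(1+u_i).
$$
We have $|\det\widehat\Psi'(0)|=\Lambda_l(z)^{-1}$. If $f$ is regular at $z$, then
$f(\widehat\Psi)^Q\equiv f(z)^Q$ modulo terms of degree at least $Q$. So
\eqref{Qexpand} gives
$$
h(\widehat\Psi(u))\equiv\sum t^cg(z)^\alpha f(z)^Q\,(1+u)^\alpha
$$
modulo such terms. Thus for $h\in\calG_0$ the coefficients of $h\circ\widehat\Psi$ in
degrees less than $Q$ are bounded by $\theta^{nQ}$, and the constant term is bounded
by $1$.

Let $\Psi$ be the truncation of $\widehat\Psi$ to degrees less than $Q$. Let
$\sigma_1,\sigma_2$ be the powers of $t$ of largest absolute value such that
$|\sigma_1|\leq\theta^{-nQ}$ and $|\sigma_2|\leq H^{-1/Q}$. Taking $h=x_i$, we see
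that $\Psi(\sigma_1u)$ has coefficients in $\calO$. Hence all coefficients of
$P_j(\Psi(\sigma_1u))$ are bounded by $H$. Taking $h=P_j$, we see that those of degree
less than $Q$ lie in $\calO$. Therefore the polydisc
$$
\Phi(u)=\Psi(\sigma_1\sigma_2u)\in\calP_N(\calO)
$$
satisfies $\|P\circ\Phi\|\leq1$. Finally, by \eqref{Lambda},
$$
|\Delta(\Phi)|=\frac{|\sigma_1\sigma_2|^n}{\Lambda_l(z)}
\geq\frac{q^{-2n}\,H^{-2n^2Q/T-n/Q}}{2C_3(\log H)^n}\,\vol(S).
$$
Since $2n^2Q/T+n/Q\leq2\eps/3$, this is at least $H^{-\eps}\vol(S)$ for large $H$.
\qed

\subsection{End of the proof}
Let $\phi:X\to Y$ and $x$ be as in Theorem \ref{main} or Theorem \ref{main'}. We may
assume that $\dim Y\geq1$. Composing with \'etale coordinates at $\phi(x)$ and
shrinking $X$, we reduce to the following situation: $Y=\bbA^{d'}$, the variety $X$ is
closed in $\bbA^n$, we have $x=0$ and $\phi(x)=0$, and $\phi$ is the restriction of a
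polynomial map, which we again call $\phi$. Choose polynomials $G=(G_1,\dots,G_c)$
which cut out $X$ near $0$ and have independent differentials there. Put
$$
\widetilde\phi=(\phi,G):\bbA^n\to\bbA^{d'+c}.
$$

Near $0$ the zero fibers of $\widetilde\phi$ and of $\phi|_X$ coincide. So in the case
of Theorem \ref{main} the map $\widetilde\phi$ satisfies (R). In the case of Theorem
\ref{main'} it satisfies (F). Indeed, its maximal minors generate $\calJ$ on $X$.
Also, the $G_i$ are part of a system of local parameters, so
$h\,(G_1\cdots G_c)^{Q-1}$ lies in $\grm^{[Q]}$ if and only if $h|_X$ lies in the
corresponding ideal on $X$. Thus Proposition \ref{affine} applies to $\widetilde\phi$.

Identify a neighborhood of $0$ in $K^n$ analytically with the product of a
neighborhood of $0$ in $X(K)$ and a ball in $K^c$, in such a way that $G$ is the
second projection. Let $\mu$ be a smooth compactly supported measure on $X(K)$ whose
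support is close enough to $0$. Let $\widetilde\mu$ be its product with Haar measure
on a small ball in $K^c$. Then $\widetilde\phi_*\widetilde\mu$ has a H\"older density
$\rho(y,v)$. Let $\chi_j$ be the characteristic function of $t^j\calO^c$ divided by
its volume. For any locally constant function $\psi$ on $K^{d'}$ we have
$$
\int(\psi\circ\phi)\,(\chi_j\circ G)\,d\widetilde\mu
=\int\psi(y)\chi_j(v)\rho(y,v)\,dy\,dv.
$$
Letting $j\to\infty$ we get $\phi_*\mu=\rho(y,0)\,dy$. This proves both theorems.
Conjecture \ref{conj} follows by partitioning the support of $\mu$ into finitely many
small compact open sets. \qed

\subsection{The converse}\label{converse}
Let $\phi:X\to Y$ be a flat morphism of smooth varieties. Assume that over every
finite extension of $K$ it takes smooth compactly supported measures to measures with
bounded density. We claim that every normal fiber $Z=\phi^{-1}(y)$, $y\in Y(k)$, which
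has a resolution $\eta:\tZ\to Z$ has rational singularities. The argument is that of
\cite{AA1}.

The fiber is a local complete intersection, so it is Cohen--Macaulay. Locally
$i_*\Omega_{Z^{sm}}$ is generated by the quotient $\omega$ of volume forms $\omega_X$
and $\omega_Y$, and we have to show that $\eta^*\omega$ is regular. Otherwise take a
general point $\widetilde z$ of its polar divisor and a finite extension $K'$ over
which all these data are defined. Let $U\subset X(K')$ be a compact open neighborhood
of $\eta(\widetilde z)$. The pole makes the integral of $|\omega|$ over
$U\cap Z^{sm}(K')$ infinite. On the other hand, let $U'\subset U$ be a compact open
set on which $\phi$ is smooth. The integral of $|\omega|$ over $U'\cap Z(K')$ is the
value at $y$ of the locally constant density of $\phi_*(1_{U'}|\omega_X|)$. It is
bounded independently of $U'$, since $\phi_*(1_U|\omega_X|)$ has bounded density.
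This is a contradiction.

\subsection{Proof of Corollary \ref{points}}
Fix $z\in Z(\FF_q)$. Identify a neighborhood of $z$ with an open subscheme of
$\phi^{-1}(0)$, where $\phi:\bbA^n\to\bbA^{n-r}$ is defined over $\FF_q$. Let
$B=z+t\calO^n$. Every zero of $\phi$ in $B$ lies in this open subscheme, so one of our
two theorems applies at that point. By compactness, $\phi_*(1_Bdx)$ has a H\"older
density $\rho$ near $0$. The number of points of $Z(\calO/t^m)$ which reduce to $z$ is
$q^{rm}$ times the average of $\rho$ over $t^m\calO^{n-r}$. This average is
$\rho(0)+O(q^{-\delta m})$. It remains to sum over $z$. \qed

\section{Some remarks on commutator maps}\label{comm}

In this section we deduce Theorem \ref{growth} from Theorem \ref{main'}. Let $\grg$ be
the Lie algebra of $G$ over $k$. For $g\geq1$ consider the maps
$$
\kappa_g:G^{2g}\to G,\quad (a_i,b_i)\mapsto\prod_{i=1}^ga_ib_ia_i^{-1}b_i^{-1};
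\qquad
\beta_g:\grg^{2g}\to\grg,\quad (X_i,Y_i)\mapsto\sum_{i=1}^g[X_i,Y_i].
$$

\subsection{Good maps}
Let $\beta:U\to V$ be a polynomial map of vector spaces over $k$ with $\beta(0)=0$.
We call it \emph{good} if its differential is surjective at some point and the map
$\beta^*:k[V]/\grm^{[Q]}\to k[U]/\grm^{[Q]}$ is injective for all powers $Q$ of $p$.
Injectivity can be checked on the one-dimensional socle. So it means that the
$(Q-1)$-st power of the product of the coordinates of $\beta$ is not in $\grm^{[Q]}$.

A product of good maps is good, and so is the composition of a good map with a linear
surjection $V\to V'$. If $\beta\circ\iota$ is good for a linear map $\iota$, then
$\beta$ is good. We shall also use the following test.

\smallskip\noindent
$(*)$ Suppose that the coordinates on $U$ can be given real weights such that each
coordinate of $\beta$ has a unique monomial of lowest weight, and the product of these
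monomials is square-free. Then $\beta$ is good.

\smallskip\noindent
Indeed, the $(Q-1)$-st power of this product is the term of lowest weight in the
polynomial considered above, and it is not in the monomial ideal $\grm^{[Q]}$. Next,
choose one variable from each of the monomials. The corresponding minor of $\beta'$ is
non-zero, since its term of lowest weight is the determinant of a diagonal matrix with
non-zero entries.

Say that a subspace $V$ of a Lie algebra $\mathfrak h$ has \emph{cost at most $g$} if
there is a linear map $\iota:U\to\mathfrak h^{2g}$ such that $\beta_g\circ\iota$ is a
good map from $U$ to $V$. By the above properties, the cost of a sum of subspaces is
at most the sum of their costs, and homomorphisms of Lie algebras do not increase the
cost. A line spanned by a commutator has cost at most $1$, because $(x,y)\mapsto xy$
is good.

\begin{Lem}\label{cost}
\begin{enumerate}
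\item The subspace $\ssl_n$ of $\gl_n$ has cost at most $3$.
\item For $n\geq3$ the Lie algebra $\ssl_n$ has cost at most $9$ in itself.
\item For $G$ as in Theorem \ref{growth}, the Lie algebra $\grg$ has cost at most
$248$ in itself.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) As coordinates on $\ssl_n$ we use the off-diagonal entries and the sums of the
first $i$ diagonal entries, $i<n$. Consider $[X^0,Y^0]+[X^1,Y^1]+[X^2,Y^2]$, where the
first four matrices are arbitrary, $X^2=\sum x_iE_{i,i+1}$ and
$Y^2=\sum y_iE_{i+1,i}$. Then
$$
[X^2,Y^2]=\sum x_iy_i(E_{ii}-E_{i+1,i+1}).
$$
Give the $x_i,y_i$ very negative weights, so that the lowest monomial of the $i$-th
diagonal coordinate is $x_iy_i$.

For $\nu\in\{0,1\}$ give $X^\nu_{i,i+a}$ the weight $2a^2-2\nu a+\nu$, and give
$Y^\nu_{i,i+b}$ the weight $2b^2+2\nu b$. The sum of these two numbers is
$(a+b)^2+(a-b-\nu)^2$. In the entry $(i,j)$ with $i\neq j$ we have $a+b=j-i$. So its
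part of lowest weight is
$$
X^\nu_{i,i+a}Y^\nu_{i+a,j}-Y^\nu_{i,i+b}X^\nu_{i+b,j},
$$
where $\nu,a,b$ are determined by $a+b=j-i$ and $a-b=\nu$. Both terms are present,
since $i+a$ and $i+b$ lie between $i$ and $j$.

Now add $\tau l$ to the weights in row $l$ of $X^\nu$ and subtract $\tau l$ from those
in row $l$ of $Y^\nu$, where $\tau>0$ is small. The weights of the two terms change by
$-\tau a$ and $\tau b$. So the first term becomes the lowest if $j>i$, and the second
if $j<i$. Either variable of this lowest monomial determines $\nu$, $a$ and $b$, hence
$j-i$, and then $i$. Thus different entries use different variables, and $(*)$
applies.

(2) For each index $i$ we embed $\gl_{n-1}$ in $\ssl_n$ by omitting the $i$-th row and
column and putting minus the trace in position $(i,i)$. The three copies of
$\ssl_{n-1}$ obtained for $i=1,2,3$ span $\ssl_n$.

(3) Since $\grg$ is spanned by commutators, its cost is at most $\dim\grg$. By this
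and (2), we may assume that $G$ has type $B_l$, $C_l$ or $D_l$ with $l\geq5$. The
maximal parabolic subgroup with Levi factor of type $A_{l-1}$ gives a grading
$\grg=\bigoplus_{|j|\leq2}\grg_j$. The piece $\grg_0$ contains $\grs=\ssl_l$ with
codimension $1$.

Each non-zero $\grg_j$ with $j\ne0$ is, up to duality, the standard representation of
$\grs$, its exterior square, or its symmetric square. The last case occurs only in
type $C_l$, where $p\neq2$. In each case there is $v_j\in\grg_j$ with
$\gl_l\cdot v_j=\grg_j$: take a non-zero vector or a form of maximal rank. So
$[v_j,\grs]$ has codimension at most $1$ in $\grg_j$. Write
$v_j=\sum c_\alpha e_\alpha$ in terms of root vectors, and let $u_j\in G(k)$ be the
product of the root elements $x_\alpha(c_\alpha)$ in any order. Then
$$
\Ad(u_j)X-X-[v_j,X]\in\grg_{2j}\qquad\text{for }X\in\grs.
$$
Hence $\grs$ and its at most four conjugates $\Ad(u_j)\grs$ span a subspace of
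codimension at most $5$. The cost of $\grg$ is therefore at most $5\cdot9+5$.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}
By Lemma \ref{cost} the map $\beta=\beta_g$ is good for $g=248$, and for $g=9$ if
$G=SL_n$ with $n\geq3$. We claim that $\kappa=\kappa_{2g}$ satisfies (F) at the
identity.

In formal coordinates we have $\kappa(x',x'')=\beta(x')+\beta(x'')$ modulo terms of
degree at least $3$, where $x',x''\in\grg^{2g}$. Let $j(x'')$ be a non-zero maximal
minor of the differential of $\beta(x'')$. It is homogeneous of degree $d=\dim G$.
Take $Q>d$. Multiply the corresponding minor of $\kappa'$ by the $(Q-1)$-st power of
the product of the coordinates of $\kappa$. Pass to the terms of lowest total degree,
and among them to those of lowest degree in $x''$. The result is $j(x'')$ times the
$(Q-1)$-st power of the product of the coordinates of $\beta(x')$. Neither factor lies
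in $\grm^{[Q]}$, and the two factors involve different variables. This proves the
claim.

By Theorem \ref{main'} there is an open subgroup $\Gamma'\subset\Gamma$ such that
$\kappa$ pushes the Haar probability measure of $(\Gamma')^{4g}$ to a measure on
$\Gamma'$ with density at most some constant $C$. Let $A$ be the quotient of $\Gamma'$
by an open normal subgroup. By Frobenius' formula, $\zeta_A(4g-2)$ equals $\#A$ times
the probability that a product of $2g$ random commutators in $A$ is trivial. So
$\zeta_A(4g-2)\leq C$ for all such $A$, and hence $\zeta_{\Gamma'}(4g-2)\leq C$.

Finally, an irreducible representation of $\Gamma'$ occurs in at most
$[\Gamma:\Gamma']$ irreducible representations of $\Gamma$, none of which has smaller
dimension. Therefore $\zeta_\Gamma(4g-2)\leq C\,[\Gamma:\Gamma']$. For $g=248$ and
$g=9$ the exponent $4g-2$ equals $990$ and $34$ respectively. \qed

\end{document}
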